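\documentclass[reqno,11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\pd}{\partial}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title{Heat kernel expansions on spheres and other closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
On a round sphere of odd dimension the small time expansion of the heat
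kernel converges, and it becomes a finite sum once a suitable constant is
added to the Laplacian.

We show that a single conjugate point of odd multiplicity on a complete
analytic manifold makes the expansion of every analytic operator of Laplace
type diverge factorially. As a consequence, the round metrics in odd
dimensions are the only analytic metrics on spheres with a convergent
expansion. We also find all smooth metrics and real potentials with a finite
expansion on spheres of any dimension $n\geq2$ and on all closed manifolds of
dimension two or three. This solves Hadamard's problem on Huygens' principle
for these manifolds.
\end{abstract}

\maketitle

\section{Convergent and finite heat kernel expansions}

The small time expansion of the heat kernel supplies the local invariants of
spectral geometry and of index theory, and its coefficients also govern
Hadamard's theory of the wave equation, see \cite{BGV,Gil,Gu}. As a rule it is
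only an asymptotic series. Occasionally it converges, or even stops, and one
would like to know when.

For $L=\Delta+V$ on a Riemannian manifold $(M,g)$ of dimension $n$, the series
in question is the formal solution
\begin{equation}\label{1.1}
K(t,x,y)=\frac{e^{-d(x,y)^2/4t}}{(4\pi t)^{n/2}}
\sum_{k=0}^{\infty}U_k(x,y)t^k,\qquad U_0(x,x)=1,
\end{equation}
of $\pd_tK=L_yK$. It is called {\em finite} if some $U_k$, and therefore every
later one, vanishes near the diagonal. By Hadamard's criterion \cite{Had,Gu},
this happens exactly when the wave operator $\pd_\tau^2-\Delta_{\R^j}-L$ on
$\R^{1+j}\times M$ satisfies Huygens' principle for some $j\geq0$. To describe
all such $L$ is {\em Hadamard's problem} for this class of wave operators.

On the real line the answer consists of the rational solutions of the
Korteweg--de Vries hierarchy that decay at infinity, see \cite{Lag,I1}.
Gr\"unbaum and Iliev \cite{GI} found the corresponding finite formulas on the
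integers, and Iliev \cite{I2} proved a converse. On $\R^n$ the problem leads to
Calogero--Moser potentials and locus configurations, see \cite{BV,CFV}. In all
of this work the space is flat and the unknowns are the coefficients of the
operator.

Much less is known when the metric is an unknown too. Finite expansions occur on
round spheres of odd dimension \cite{LP} and, more generally, on symmetric spaces
with even root multiplicities \cite{ChV,BOP}. The classical converse results,
surveyed in \cite{Gu}, rest on curvature identities extracted from one fixed
equation $U_k=0$, mostly $U_1=0$ in four space-time dimensions. As for
convergence, Borel summability has been proved for certain potentials on $\R^n$
\cite{Har}, and the divergent series of hyperbolic spaces have been studied in
detail \cite{Dun}.

Our aim is to give an obstruction that applies to arbitrary metrics and to all
orders at once. For analytic data one always has $\|U_k\|\leq C^{k+1}k!$ near the
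diagonal. We call the expansion {\em subfactorial} if
\begin{equation}\label{1.2}
\lim_{k\to\infty}\big(\|U_k(x,y)\|/k!\big)^{1/k}=0
\end{equation}
on a set of pairs $(x,y)$ of positive measure, with $d(x,y)$ less than the
injectivity radius at $x$. Finite and convergent expansions are subfactorial. We
prove three things.

\begin{itemize}
\item On a complete analytic manifold, a subfactorial expansion forces every
conjugate point to have even multiplicity (Theorem \ref{th5.1}).
\item On a sphere it forces the metric to be round and the dimension to be odd.
On a manifold with $\pi_2\neq0$, for instance a closed simply connected K\"ahler
manifold, it cannot occur at all (Theorem \ref{th5.2}).
\item For smooth $g$ and real $V$, on a sphere of dimension $n\geq2$ or on a
closed manifold of dimension two or three, the expansion is finite exactly when
$g$ has constant curvature $\kappa$, $V=-(n-1)^2\kappa/4$, and either $n$ is odd
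or $\kappa=0$ (Theorem \ref{th5.3}).
\end{itemize}

The first two statements hold for all operators of Laplace type, including the
Hodge Laplacian and the square of the Dirac operator. We do not obtain a
classification on all closed manifolds; what is left open is described at the
end.

Two familiar ideas lie behind the proofs. The growth of the late terms of an
asymptotic series reflects neighbouring critical points \cite{BH}, and waves near
a caustic are modelled on special functions such as the Airy function \cite{Lud}.
The contribution here is to turn these ideas into lower bounds near the diagonal,
and then into rigidity.

The mechanism can be seen on the unit sphere $S^n$ with $L=\Delta-(n-1)^2/4$. Put
$r=d(x,y)$. Then $U_0=(r/\sin r)^{(n-1)/2}$, and as $r\to\pi$ one finds
$U_k=(\pi-r)^{-k-(n-1)/2}(c_k+O(\pi-r))$, where
\begin{equation}\label{1.3}
c_k=\frac{(2k-1)^2-(n-2)^2}{4\pi k}\,c_{k-1}.
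\end{equation}
This is the recurrence for the asymptotic series of a Bessel function of order
$(n-2)/2$. If $n$ is even, $c_k$ grows like $k!$ up to a geometric factor. If
$n=2j+1$ the recurrence stops, and so does the expansion:
\begin{equation}\label{1.4}
K=\Big(-\frac{1}{2\pi\sin r}\,\frac{\pd}{\pd r}\Big)^j\,
\frac{e^{-r^2/4t}}{\sqrt{4\pi t}}.
\end{equation}
With $\sinh r$ in place of $\sin r$, the same formula serves for $\Delta+j^2$ on
hyperbolic space.

In Section 2 we continue the coefficients $U_k$ past the conjugate points and
show that \eqref{1.2} is carried along. Section 3 describes the exponential map
near a generic conjugate point, and Section 4 collects some facts special to
finite expansions. The three theorems are proved in Section 5, which ends with an
example.

\section{Hadamard's coefficients beyond the conjugate points}

In this section and the next, $M$ is a connected, complete, real analytic
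Riemannian manifold of dimension $n\geq2$. The operator
$L=\mathrm{tr}\,\nabla^2+V$ is of Laplace type: $\nabla$ is an analytic
connection on an analytic vector bundle $\cF$, and $V$ is an analytic
endomorphism of $\cF$. No symmetry is assumed. The coefficient $U_k(x,y)$ maps
$\cF_x$ to $\cF_y$.

We write $y=\exp_xv$ and regard $U_k$ as a function of $v\in TM$. Let $\theta(v)$
be the Jacobian determinant of $\exp_x$ at $v$, and let $\Pi(v)$ be parallel
transport along the geodesic. Let $\cE=v\cdot\pd_v$ be the radial vector field,
acting on sections by covariant differentiation. The heat equation for \eqref{1.1}
amounts to the transport equations
\begin{equation}\label{2.1}
\big(\cE+\tfrac12\cE\log\theta+k\big)U_k=LU_{k-1},
\qquad U_{-1}=0,\quad U_0(0)=\Id.
\end{equation}
They have a unique solution that is smooth at $v=0$, and $U_0=\theta^{-1/2}\Pi$,
see \cite[Chapter 2]{BGV}. To avoid square roots we put
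$$u_k=\theta^{1/2}U_k.$$

The next proposition allows us to test \eqref{1.2} far from the diagonal.

\begin{Proposition}\label{pr2.1}
Let $B\subset M$ be open, connected and relatively compact, let $R>0$, and put
$Z=\{v\in T_xM:\ x\in B,\ |v|<R\}$. There is a connected complex neighbourhood
$\Omega$ of $Z$, independent of $k$, with the following properties.
\begin{enumerate}
\item[(i)] Each $u_k$ extends meromorphically to $\Omega$ with poles only on
$\{\theta=0\}$, and \eqref{2.1} remains valid.
\item[(ii)] If \eqref{1.2} holds on a subset of $Z$ of positive measure, then
$(\|u_k\|/k!)^{1/k}\to0$ uniformly on compact subsets of
$\Omega\setminus\{\theta=0\}$.
\end{enumerate}
\end{Proposition}

We need two lemmas. The first is Hadamard's classical estimate, and the second is
a standard fact of the kind that goes back to Hartogs.

\begin{Lemma}\label{le2.2}
Every point of the diagonal has a complex neighbourhood on which all the $U_k$
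are holomorphic and satisfy $\|U_k\|\leq C^{k+1}k!$.
\end{Lemma}

\begin{proof}
Use normal coordinates at $x$ and trivialize $\cF$ by $\Pi$. Then $u_0=\Id$ and
$$u_j(v)=\int_0^1s^{j-1}(Pu_{j-1})(sv)\,ds,\qquad P=\theta^{1/2}L\theta^{-1/2}.$$
The coefficients of $P$ are holomorphic and bounded on a polydisc of radius
$2\delta$, locally uniformly for complex $x$. Denote by $\|\cdot\|_r$ the
supremum on the polydisc of radius $r$. For $1\leq j\leq k$ and
$r+\delta/k\leq2\delta$, Cauchy's inequalities give
$\|u_j\|_r\leq C_0k^2j^{-1}\|u_{j-1}\|_{r+\delta/k}$. Hence
$\|u_k\|_\delta\leq(C_0k^2)^k/k!\leq(C_0e^2)^kk!$.
\end{proof}

\begin{Lemma}\label{le2.3}
Let $f_k$ be vector valued holomorphic functions on a polydisc $D\subset\C^p$,
with $\|f_k\|\leq C^{k+1}k!$. Suppose that $(\|f_k\|/k!)^{1/k}\to0$ on a set of
positive $p$-dimensional measure in a translate of $\R^p$. Then the convergence
holds locally uniformly on $D$.
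\end{Lemma}

\begin{proof}
For a suitable constant $C_1$ the functions
$\varphi_k=k^{-1}\log(\|f_k\|/k!)-C_1$ are negative and plurisubharmonic, or
identically $-\infty$. If they do not tend to $-\infty$ locally uniformly, a
subsequence converges in $L^1_{\mathrm{loc}}$ \cite[Theorem 4.1.9]{Hor}. By
Egorov's theorem we can thin it out so that $\varphi_{k_j}\leq-2^j$ on a fixed
set $E$ of positive measure in the translate of $\R^p$.

Then $\varphi=\sum2^{-j}\varphi_{k_j}$ is plurisubharmonic, locally integrable,
and equal to $-\infty$ on $E$. However, a subharmonic function on a disc that
equals $-\infty$ on a linear set of positive length is identically $-\infty$.
Applying this in one variable at a time, with Fubini's theorem, we get
$\varphi\equiv-\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr2.1}]
The points within distance $R$ of $B$ form a relatively compact set. We can
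therefore choose an integer $\ell\geq2$ so large that Lemma \ref{le2.2} applies
to all pairs of such points at distance at most $R/\ell$. For $v\in Z$ put
$y_0=x$ and $y_\ell=\exp_xv$, and consider the formal integral
\begin{equation}\label{2.2}
J=\int K(t/\ell,y_{\ell-1},y_\ell)\cdots K(t/\ell,y_0,y_1)\,
dy_1\cdots dy_{\ell-1}.
\end{equation}
Its phase $\ell\sum d(y_{j-1},y_j)^2$ has the critical point
$y_j=\exp_x(jv/\ell)$, with critical value $|v|^2$. We define $J$ by expanding at
this point according to Laplace's method. All the data extend holomorphically to
a connected complex neighbourhood $\Omega$ of $Z$.

Let $D(v)$ be the Hessian determinant of the phase with respect to the metric.
The formula for the coefficients in Laplace's method \cite[Theorem 7.7.5]{Hor}
gives
$$J=\frac{e^{-|v|^2/4t}}{(4\pi t)^{n/2}}\,D^{-1/2}\sum_{k\geq0}W_k(v)t^k,$$
where $D^{3k}W_k$ is holomorphic on $\Omega$. The leading term is a constant
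times the product of the $\ell$ factors $U_0$. Hence $W_0=h\Pi$, where $h$ is a
holomorphic function without zeros.

We claim that $J=K$ for small real $v$. The heat kernel of a closed manifold
satisfies the backward equation as well as the forward one. The Taylor
coefficients of the $U_k$ at the diagonal are local, so by analyticity the series
$K$ satisfies both equations too. Differentiate \eqref{2.2} in $t$, and integrate
by parts to move each resulting $L$ to the variable $y_\ell$. This gives
$\pd_tJ=LJ$. At $v=0$ the leading coefficient of $J$ is $\Id$, as in flat space.
The claim follows from uniqueness in \eqref{2.1}.

Comparing coefficients, we get $D=h^2\theta$ and $u_k=W_k/h$ for small $v$. The
first identity extends to $\Omega$, and the second provides the continuation of
$u_k$. This proves (i).

Next we show that $\|u_k\|\leq C^{k+1}k!$ near each point of
$\Omega\setminus\{\theta=0\}$. There the holomorphic Morse lemma with parameters
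turns the phase into $|v|^2+\sum w_i^2$. By Lemma \ref{le2.2} the amplitude
becomes $\sum b_k(w)t^k$, with $\|b_k\|\leq C^{k+1}k!$ on a fixed polydisc. Up to
a factor independent of $k$, the coefficient $W_k$ is
$\sum_j\Delta_w^jb_{k-j}(0)/j!$. The required bound follows from
$\|\Delta_w^jb(0)\|\leq C^j(2j)!\sup\|b\|$ and $(2j)!\,(k-j)!/j!\leq4^kk!$.

Under the hypothesis of (ii), Lemma \ref{le2.3} gives the desired convergence on
some polydisc. Since $\Omega\setminus\{\theta=0\}$ is connected, the same lemma
carries it to every point along a chain of overlapping polydiscs.
\end{proof}

\section{The exponential map near a conjugate point}

Fix $x\in M$. A vector $v\in T_xM$ is {\em conjugate} if $\theta(v)=0$, and its
{\em multiplicity} is the dimension of the kernel of $d\exp_x$ at $v$. We use two
standard facts, see \cite{Mil,War}. The multiplicity equals the order of the zero
of $s\mapsto\theta(sv)$ at $s=1$. The {\em index} of $v$, that is, the sum of the
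multiplicities of the vectors $sv$ with $0<s<1$, is locally constant on
$\{\theta\neq0\}$.

Call a conjugate vector {\em regular} if, near it, $\theta$ is $\rho^m$ times an
analytic function without zeros, where $\rho$ is analytic and $\cE\rho\neq0$. The
multiplicity is then $m$ all along the hypersurface $\Sigma=\{\rho=0\}$.

The following normal forms are essentially those of Warner \cite{War}. We give a
proof because we need the second one along a whole sphere $S^m$. Exponential maps
whose kernels integrate to compact fibres also appear in the theory of taut
submanifolds \cite{Wie}.

\begin{Proposition}\label{pr3.1}
Let $\Sigma$ be a small connected piece of the set of regular conjugate vectors,
of multiplicity $m$. Then one of the following holds.
\begin{enumerate}
\item[(F)] We have $m=1$. Near some point of $\Sigma$ there are analytic
coordinates $(z,\rho)$ in $T_xM$ and $(z,f)$ in $M$ such that
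$$\exp_x(z,\rho)=(z,\rho^2),\qquad\cE\rho\neq0.$$
\item[(P)] There are analytic local coordinates
$(z,w)\in\R^{n-1-m}\times\R^{m+1}$ in $M$, with
$\langle dw_i,dw_j\rangle=\delta_{ij}$ on $\{w=0\}$, and an analytic local
diffeomorphism $\Theta(z,\omega,\rho)$ into $T_xM$, defined for small $z,\rho$
and all $\omega\in S^m$, such that
$$\exp_x\Theta(z,\omega,\rho)=(z,\rho\omega),\qquad
\cE\rho=e(z)+O(\rho),\quad e(z)>0.$$
If $m=n-1$, then $\Sigma$ lies in a sphere centred at $0$, all of which is
conjugate and is mapped to one point.
\end{enumerate}
\end{Proposition}

Before the proof we note that there are enough regular vectors.

\begin{Lemma}\label{le3.2}
Every conjugate vector $v_0$ is a limit of regular ones. If $v_0$ has odd
multiplicity, they can be chosen of odd multiplicity.
\end{Lemma}

\begin{proof}
By the Weierstrass preparation theorem, $\theta$ is near $v_0$ a unit times a
monic polynomial in $|v|$, with coefficients that are real analytic in the
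direction of $v$. On a dense open set of directions the number of distinct
complex roots is locally constant. There the roots are analytic functions with
constant multiplicities, so the real roots are regular conjugate vectors. As the
index is locally constant, their multiplicities on each nearby ray add up to the
multiplicity of $v_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr3.1}]
Suppose first that at some point of $\Sigma$ the kernel of $d\exp_x$ is not
tangent to $\Sigma$. Near this point $\exp_x|_\Sigma$ has constant rank $n-m$.
Choose coordinates $(z,f)\in\R^{n-m}\times\R^m$ in $M$ in which its image is
$\{f=0\}$. Complete $z\circ\exp_x$ and $\rho$ to coordinates $(z,b,\rho)$ in
$T_xM$, with $b\in\R^{m-1}$. Then $\exp_x=(z,G(z,b,\rho))$ and $G=0$ on $\Sigma$.

Since $d\exp_x$ has rank $n-m$ on $\Sigma$, also $\pd_\rho G=0$ there. Thus
$G=O(\rho^2)$, and the Jacobian $\det(\pd_bG,\pd_\rho G)$ is $O(\rho^{2m-1})$. But
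it vanishes to order exactly $m$. Hence $m=1$ and $G$ is $\rho^2$ times a unit.
Rescaling $\rho$, and changing the sign of $f$ if necessary, we obtain (F).

Suppose now that the kernel is tangent to $\Sigma$ everywhere. After shrinking
$\Sigma$, the map $\exp_x|_\Sigma$ is a submersion with connected fibres onto a
connected submanifold $N$ of dimension $n-1-m$. By Gauss' lemma the kernel is
orthogonal to $v$, so $|v|=T(\exp_xv)$ for an analytic function $T$ on $N$.

Let $\xi$ be the unit velocity with which the geodesic given by $v\in\Sigma$
arrives at $q=\exp_xv$. By Gauss' lemma again, the component of $\xi$ tangent to
$N$ is $\nabla T(q)$. Moreover $\xi\notin T_qN$, because $v$ is transversal to
$\Sigma$ and $d\exp_x$ has rank $\dim N+1$. Therefore
\begin{equation}\label{3.1}
\xi=\nabla T(q)+\beta(q)\nu,\qquad\beta=\sqrt{1-|\nabla T|^2}>0,
\end{equation}
where $(q,\nu)$ belongs to the unit normal bundle $SN$.

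Use \eqref{3.1} to define $\xi(q,\nu)$ on all of $SN$, and follow the geodesic
with this velocity backwards for time $T(q)$. This defines an analytic map from
$SN$ to $TM$ that recovers $v$ from $(q,\nu)$. Hence $v\mapsto(q,\nu)$ is an
immersion of $\Sigma$ into $SN$, and it is open since both have dimension $n-1$.
So the analytic map $(q,\nu)\mapsto\exp_q(-T(q)\xi(q,\nu))$ equals $x$ on an open
set. As $SN$ is connected, it equals $x$ everywhere.

We obtain in this way an analytic map $\sigma:SN\to T_xM$ with
$|\sigma(q,\nu)|=T(q)$. The map $\Theta(q,\nu,s)=(1+s/T(q))\,\sigma(q,\nu)$
satisfies
$$\exp_x\Theta(q,\nu,s)=\exp_q\big(s\,\xi(q,\nu)\big).$$
The velocity of the geodesic on the right defines a map $(q,\nu,s)\mapsto TM$.
It is an immersion at $s=0$, because $\xi\notin T_qN$, and it factors through
$\Theta$. Thus $\Theta$ is a local diffeomorphism near $s=0$, and in these
variables $\cE=(T+s)\pd_s$.

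Choose coordinates $(z,w)$ with $N=\{w=0\}$, such that the vectors $\pd_{w_i}$
form an orthonormal normal frame along $N$. The point $\exp_q(s\xi)$ has
coordinates $z=z(q)+O(s)$ and $w=s(\beta\nu+O(s))$. Define
$\rho=s\,|\beta\nu+O(s)|$ and $\omega=w/\rho$. Then
$(q,\nu,s)\mapsto(z,\omega,\rho)$ is an analytic change of variables near $s=0$,
and $\cE\rho=T\beta+O(\rho)$. This gives (P).

If $m=n-1$, then $N$ is a point and $\sigma$ is a local diffeomorphism from
$S^{n-1}$ to the sphere $|v|=T$. It is therefore onto, which proves the last
assertion.
\end{proof}

\section{Some properties of finite expansions}

In this section $M$ is closed and connected, $n\geq2$, and $L=\Delta+V$ is
scalar, with $g$ and $V$ smooth and real. We write $S$ for the scalar curvature
and put $\cA_k=\int_MU_k(x,x)\,dx$. We shall use the formulas \cite{Gil}
\begin{equation}\label{4.1}
\cA_1=\int_M\Big(V+\frac S6\Big),\qquad
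\cA_2=\int_M\Big[\frac12\Big(V+\frac S6\Big)^2
+\frac{|\Rm|^2-|\Ric|^2}{180}\Big].
\end{equation}

The first proposition makes the preceding sections available for smooth metrics.
The second treats the two situations to which Section 5 will reduce Hadamard's
problem.

\begin{Proposition}\label{pr4.1}
If the expansion of $L$ is finite, then $g$ and $V$ are real analytic in harmonic
coordinates.
\end{Proposition}

\begin{proof}
Vary $g$ and $V$. From $\delta\,\Tr\,e^{tL}=t\,\Tr(\delta L\,e^{tL})$ we see that
$\delta\cA_k$ depends linearly on $U_{k-1}$, $U_k$ and their derivatives at the
diagonal. So $(g,V)$ is a critical point of $\cA_k$ for all large $k$. Fix such a
$k$, with $k\geq3$ and $2k>n$.

Give $\Rm$ and $V$ weight $2$, and each covariant derivative weight $1$. Branson,
Gilkey and {\O}rsted \cite{BGO} proved that, up to a nonzero constant factor,
\begin{align*}
\cA_k=\int_M\Big[&(k^2-k-1)|\nabla^{k-2}S|^2+2|\nabla^{k-2}\Ric|^2
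+4(4k^2-1)|\nabla^{k-2}V|^2\\
&+4(2k+1)(k-1)\langle\nabla^{k-2}S,\nabla^{k-2}V\rangle+\cdots\Big].
\end{align*}
The omitted terms have weight $2k$ and are at least cubic in $\Rm$, $V$ and their
derivatives.

Write $\equiv$ for equality modulo terms of the same weight that are at least
quadratic, and put $s=\Delta^{k-2}S$, $w=\Delta^{k-2}V$. The usual formulas for
$\delta S$ and $\delta\Ric$, together with the contracted Bianchi identity, give
the Euler--Lagrange equations
\begin{gather}
(k-1)s+2(2k-1)w\equiv0,\label{4.2}\\
2\Delta^{k-1}\Ric\equiv2\nabla^2s-(\Delta s)g+(\nabla^2-g\Delta)\phi,\label{4.3}
\end{gather}
where $\phi=2(k^2-k-1)s+4(2k+1)(k-1)w$. By \eqref{4.2} we have
$\phi\equiv-2ks/(2k-1)$. The trace of \eqref{4.3} then reduces to
$(n-2k)\Delta s\equiv0$, so $\Delta s\equiv0$. Applying $\Delta$ to \eqref{4.3}
and $\Delta^2$ to \eqref{4.2}, we arrive at
$$\Delta^k\Ric\equiv0,\qquad\Delta^kV\equiv0.$$

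These equations have weight $2k+2$. Their nonlinear terms therefore contain at
most $2k$ derivatives of $g$ and $2k-2$ derivatives of $V$. In harmonic
coordinates $\Ric_{ij}=-\frac12g^{ab}\pd_a\pd_bg_{ij}$ plus terms of first order
\cite{DK}. We thus have an analytic elliptic system, of order $2k+2$ in $g$ and
$2k$ in $V$, with diagonal principal part. Smooth solutions of such a system are
analytic \cite{Mor}.
\end{proof}

Harmonic functions of an analytic metric are analytic, so the harmonic
coordinates form an analytic atlas. In particular, the $U_k$ with $k$ large
vanish wherever $d(x,y)$ is less than the injectivity radius, both on $M$ and on
its universal cover $\tM$.

\begin{Proposition}\label{pr4.2}
Assume that the expansion of $L$ is finite.
\begin{enumerate}
\item[(i)] If $n\leq3$ and $M$ has no conjugate points, then $g$ has constant
curvature $\kappa$ and $V=-(n-1)^2\kappa/4$. If $n=2$, then $\kappa=0$.
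\item[(ii)] If $M$ is the unit sphere and $n$ is odd, then $V=-(n-1)^2/4$.
\end{enumerate}
\end{Proposition}

The proof uses the wave equation and a lemma on division of differential
operators. Put $H=-L$ on $\tM$, and suppose that $U_k=0$ for $k>k_0$. Hadamard's
parametrix \cite[Section 17.4]{Hor} then has no error term. By uniqueness for the
wave equation, for $\tau>0$ less than the injectivity radius,
\begin{equation}\label{4.4}
\frac{\sin\tau\sqrt H}{\sqrt H}(x,y)=\frac{\pi^{(1-n)/2}}{2}
\sum_{k=0}^{k_0}4^{-k}U_k(x,y)\,\chi_+^{k+(1-n)/2}\big(\tau^2-d(x,y)^2\big).
\end{equation}
Here $\chi_+^a(s)=s_+^a/\Gamma(a+1)$, continued analytically in $a$. The
functions of $H$ that occur below are entire, so the sign of its spectrum plays
no role.

\begin{Lemma}\label{le4.3}
Let $n\geq3$, and let $\cD$ be the ring of differential operators on $M$. If
$P\in\cD$ commutes with $H$ and $P^2\in\cD H$, then $P\in\cD H$.
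\end{Lemma}

\begin{proof}
Write $P=AH+P_1$ with $P_1$ of least possible order, and suppose $P_1\neq0$. Then
$P^2=APH+P_1AH+P_1^2$, so $P_1^2\in\cD H$. Hence $|\xi|^2$ divides the square of
the principal symbol of $P_1$. Since $|\xi|^2$ is irreducible, it divides the
symbol itself, and the quotient is smooth. We can then lower the order of $P_1$,
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr4.2}]
(i) The injectivity radius of $\tM$ is infinite, so \eqref{4.4} holds for all
$\tau>0$. Insert its derivative in $\tau$ into
$$e^{-tH}=\frac1{\sqrt{\pi t}}\int_0^\infty e^{-\tau^2/4t}\cos(\tau\sqrt H)\,d\tau.$$
The $k$th term produces the $k$th term of \eqref{1.1}, so the finite sum
\eqref{1.1} is the true heat kernel of $\tM$. By the spectral theorem
$$(4\pi t)^{-n/2}\sum_{k=0}^{k_0}U_k(x,x)t^k=\int e^{-t\lambda}\,d\mu_x(\lambda),
\qquad t>0,$$
for a positive measure $\mu_x$. The left side grows at most polynomially as
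$t\to\infty$, so $\mu_x$ is carried by $[0,\infty)$. Both sides are then
nonincreasing, and $U_k(x,x)=0$ for $k>n/2$. In particular $\cA_2=0$.

Now $|\Rm|^2-|\Ric|^2$ equals $S^2/2$ for $n=2$ and $3|\Ric-Sg/3|^2$ for $n=3$.
By \eqref{4.1}, $V=-S/6$ and the metric is flat in the first case and of constant
curvature in the second. This proves (i).

(ii) Since $n$ is odd, \eqref{4.4} is a polynomial in $\tau$ of degree at most
$2k_0$ in the region $d<\tau<\pi$. Apply $\pd_\tau^{2j}$ and $\pd_\tau^{2j+1}$
with $j>k_0$, and let $\tau\to\pi$. We find that the kernels of
$$H^j\,\frac{\sin\pi\sqrt H}{\sqrt H}\qquad\text{and}\qquad H^j\cos\pi\sqrt H$$
are supported in $\{d=\pi\}$. By Peetre's theorem that local operators are
differential, each of them is a differential operator composed with the antipodal
map. The product of two such operators lies in $\cD$. With $p=2j$, the double
angle formulas show that
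$$P=H^p\cos2\pi\sqrt H\qquad\text{and}\qquad
Q=H^p\,\frac{\sin2\pi\sqrt H}{\sqrt H}$$
belong to $\cD$. They commute with $H$ and satisfy
\begin{equation}\label{4.5}
P^2+HQ^2=H^{2p}.
\end{equation}

The elliptic operator $H$ is not a zero divisor in $\cD$. By \eqref{4.5} and
Lemma \ref{le4.3} we have $P=P_1H$, where $P_1$ again commutes with $H$. Then
$Q^2=H^{2p-1}-P_1^2H$, so in the same way $Q=Q_1H$. The pair $P_1,Q_1$ satisfies
\eqref{4.5} with $p-1$ in place of $p$. After $p$ steps we get $Q=Q_pH^p$ with
$Q_p\in\cD$.

On the orthogonal complement of the finite dimensional space $\ker H$, the
operator $Q_p$ agrees with $\sin(2\pi\sqrt H)/\sqrt H$, which is compact on
$L^2$. A compact differential operator is zero. Hence every eigenvalue of $H$
lies in the set $\{a^2/4:\ a=0,1,2,\dots\}$.

Write $H=H_0-W$ with $H_0=-\Delta+(n-1)^2/4$. The eigenvalues of $H_0$ lie in the
same set. By the min-max principle, the ordered eigenvalues of $H$ and $H_0$
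differ by at most $\sup|W|$. As the gaps in this set tend to infinity, they
coincide with finitely many exceptions.

The two heat traces therefore differ by an entire function of $t$. Their
expansions contain only the powers $t^{k-n/2}$, which are not integral, so $H$
and $H_0$ have the same $\cA_k$. By \eqref{4.1} we get first $\int W=0$ and then
$\int W^2=0$.
\end{proof}

\section{Heat kernel expansions on curved manifolds}

We can now prove the main results. In the first two theorems $M$ and $L$ are as
in Section 2: $M$ is connected, complete and analytic, $n\geq2$, and $L$ is any
analytic operator of Laplace type.

\begin{Theorem}\label{th5.1}
If $M$ has a conjugate point of odd multiplicity, then
$$\limsup_{k\to\infty}\big(\|U_k(x,y)\|/k!\big)^{1/k}>0$$
for almost every pair $(x,y)$ with $d(x,y)$ less than the injectivity radius at
$x$. In particular, at these pairs the series \eqref{1.1} diverges for every
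$t\neq0$.
\end{Theorem}

\begin{proof}
Assume that the expansion is subfactorial. By Lemma \ref{le3.2} there is a
regular conjugate vector of odd multiplicity $m$ at some point $x$. We use the
coordinates of Proposition \ref{pr3.1}, and take $B$ and $R$ so large that
Proposition \ref{pr2.1}(ii) applies on their domain. In both cases $\theta$ is
$\rho^m$ times a unit. Let $e(z)\neq0$ be the value of $\cE\rho$ at $\rho=0$.

Trivialize $\cF$ near the image of $\{\rho=0\}$. By Proposition \ref{pr2.1}(i),
$U_k=\theta^{-1/2}u_k$ is then $\rho^{-m/2}$ times a matrix valued Laurent series
in $\rho$ with finite principal part. For an analytic coefficient $c$ independent
of $\rho$ we have
\begin{equation}\label{5.1}
\big(\cE+\tfrac12\cE\log\theta+k\big)\big(c\,\rho^{-m/2-j}\big)
=\rho^{-m/2-j-1}\big(-jec+O(\rho)\big).
\end{equation}
Thus the leading pole of $LU_{k-1}$ determines that of $U_k$.

{\em Case} (F). Here $\pd_f=(2\rho)^{-1}\pd_\rho$. Let $\gamma>0$ be the value of
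$|df|^2$ at $f=0$. Then $L=\gamma\pd_f^2$ plus terms that lower the order in
$\rho$ by at most $2$, and $\pd_f^2\rho^{-p}=\frac14p(p+2)\rho^{-p-4}$. From
\eqref{2.1} and \eqref{5.1} we obtain by induction
$U_k=\rho^{-1/2-3k}(c_k(z)+O(\rho))$, where $c_0\neq0$ and
\begin{equation}\label{5.2}
c_k=-\frac{\gamma\,(3k-\frac52)(3k-\frac12)}{12\,e\,k}\,c_{k-1}.
\end{equation}
At a fixed real $z$, therefore, $\|c_k\|\geq a^{k+1}k!$ for some $a>0$.

{\em Case} (P). Now
$$L=\pd_\rho^2+\frac m\rho\,\pd_\rho+\frac1{\rho^2}\Delta_{S^m}+\cdots,$$
where the omitted terms lower the order in $\rho$ by at most $1$. In the same way
we get $U_k=\rho^{-m/2-k}(c_k(z,\omega)+O(\rho))$, where $c_0\neq0$ and
$$-e\,k\,c_k=\Big[\Big(k-\frac12\Big)^2-\frac{(m-1)^2}4+\Delta_{S^m}\Big]c_{k-1}.$$

Fix a real $z$. The coefficients $c_k$ are defined on the whole sphere $S^m$, and
$e$ does not depend on $\omega$. Choose $l$ such that the component $c_0^{(l)}$
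of $c_0$ in the spherical harmonics of degree $l$ is nonzero. Since
$\Delta_{S^m}=-l(l+m-1)$ on these harmonics,
\begin{equation}\label{5.3}
c_k^{(l)}=\frac{(-1)^k}{e^k\,k!}\prod_{j=1}^k
\Big[\Big(j-\frac12\Big)^2-\Big(l+\frac{m-1}2\Big)^2\Big]\,c_0^{(l)}.
\end{equation}
As $m$ is odd, $l+(m-1)/2$ is an integer. No factor in the product vanishes, and
the $j$th factor is asymptotic to $j^2$. So $\sup_\omega\|c_k\|\geq a^{k+1}k!$
for some $a>0$.

To finish, put $b=3$ in case (F) and $b=1$ in case (P), and keep $z$ fixed. The
function $\rho^{bk}u_k$ is holomorphic in $\rho$ on a disc
$|\rho|\leq\varepsilon$ that does not depend on $k$ or $\omega$. Its value at $0$
is $c_k$ times a nonvanishing factor independent of $k$. By the maximum principle
$$\sup\|c_k\|\leq C\varepsilon^{bk}\sup_{|\rho|=\varepsilon}\|u_k\|,$$
where in case (P) both suprema run over $\omega\in S^m$ as well. The set on the
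right is a compact subset of $\Omega\setminus\{\theta=0\}$. Proposition
\ref{pr2.1}(ii) gives $(\sup\|c_k\|/k!)^{1/k}\to0$, which contradicts the lower
bounds above.
\end{proof}

To pass from conjugate points to the metric we use Morse theory and the
Wiedersehen theorem of Green, Berger, Kazdan, Weinstein and Yang, see
\cite[Appendices D and E]{Bes} and \cite{Yang}. It says that a closed Riemannian
manifold is a round sphere if, for some $T>0$, all geodesics of length $T$ are
minimizing and those with a common starting point have a common endpoint.

\begin{Theorem}\label{th5.2}
Suppose that the expansion of $L$ is subfactorial, for instance convergent near
the diagonal.
\begin{enumerate}
\item[(i)] The integral homology of the loop space of $\tM$ is free and vanishes
in odd degrees. In particular $\pi_2(M)=0$, and $\pi_{2j}(M)\otimes\Q=0$ for all
$j\geq1$.
\item[(ii)] If $\tM$ is closed and has the rational homology of a sphere, then
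$n$ is odd and $\tM$ is a round sphere. The same conclusion holds whenever $\tM$
is closed and $n\leq5$ or $n=7$.
\item[(iii)] If $\tM$ is contractible, then $M$ has no conjugate points. If $M$
is a torus, then it is flat.
\end{enumerate}
In particular, the Laplacian of an analytic metric on $S^n$ has a convergent
expansion if and only if $n$ is odd and the metric is round.
\end{Theorem}

\begin{proof}
We work on $\tM$. Let $y$ be a regular value of $\exp_x$. The loop space has the
homotopy type of a CW complex with one $j$-cell for each geodesic of index $j$
from $x$ to $y$ \cite[Theorem 17.3]{Mil}. By Theorem \ref{th5.1} all indices are
even. So the homology is free, it vanishes in odd degrees, and its rank in degree
$j$ is the number of geodesics of index $j$.

The group $\pi_2(M)$ is the first homology group of the loop space. By the
Cartan--Serre theorem, the rational homotopy of a loop space injects into its
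rational homology. This proves (i).

A vector that is not conjugate can be moved slightly, without changing its index,
so that its image is a regular value. Hence its index is a degree in which the
rational homology of the loop space is nonzero. If $\tM$ is contractible, all
indices are $0$ and there are no conjugate points. A torus without conjugate
points is flat, by the theorem of Burago and Ivanov \cite{BI}. This proves (iii).

For (ii), suppose that $\tM$ is closed. It is $2$-connected by (i). If $n\leq5$,
Poincar\'e duality makes it a homology sphere. If $n=7$, the Hurewicz map
$\pi_4\to H_4$ is onto, so $b_3=b_4=0$ by (i), and $\tM$ is a rational homology
sphere. It remains to treat rational homology spheres.

By the Serre spectral sequence, the rational homology of the loop space then has
rank one in the degrees divisible by $n-1$, and is zero otherwise. So $n$ is odd,
every point has conjugate points, and all indices are divisible by $n-1$. A
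multiplicity is a jump of the index and lies between $1$ and $n-1$. All
multiplicities therefore equal $n-1\geq2$.

By Lemma \ref{le3.2} and Proposition \ref{pr3.1}, the conjugate vectors at $x$
form a union of spheres centred at $0$, whose radii are isolated. Let $T(x)$ be
the least radius, and let $q(x)$ be the point to which that sphere is mapped.

Each regular value of $\exp_x$ is reached by exactly one geodesic of index $0$,
which must be the minimizing one. Since regular values are dense and $\exp_x$ is
open on the ball $|v|<T(x)$, every geodesic from $x$ of length $T(x)$ is
minimizing. No geodesic minimizes beyond a conjugate point, so every $y$ lies on
one of these geodesics. Thus
$$d(x,y)+d(y,q(x))=T(x)\qquad\text{for all }y.$$
Adding the cases $y=x'$ and $y=q(x')$, we get
$$2T(x)=d(x,x')+d(x',q(x))+d(x,q(x'))+d(q(x),q(x')).$$
The right side is symmetric in $x$ and $x'$, so $T$ is constant. By the
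Wiedersehen theorem $\tM$ is round.

Conversely, on the unit sphere of dimension $2j+1$ the expansion of $\Delta$ is
$e^{j^2t}$ times \eqref{1.4}, and it converges for all $t$.
\end{proof}

For finite expansions we can drop analyticity and determine the potential as
well.

\begin{Theorem}\label{th5.3}
Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension
$n\geq2$, and let $V$ be a smooth real function. Assume one of the following:
\begin{enumerate}
\item[(a)] $n\leq3$;
\item[(b)] $\tM$ is closed and has the rational homology of a sphere;
\item[(c)] $\pi_1(M)$ is finite and $n\in\{4,5,7\}$.
\end{enumerate}
Then $\Delta+V$ has a finite heat kernel expansion if and only if $g$ has
constant curvature $\kappa$,
$$V=-\frac{(n-1)^2}4\,\kappa,$$
and either $n$ is odd or $\kappa=0$. Equivalently, these are the only $g$ and $V$
for which $\pd_\tau^2-\Delta_{\R^j}-\Delta-V$ satisfies Huygens' principle for
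some $j$.
\end{Theorem}

\begin{proof}
The listed operators have finite expansions. This is clear for $\kappa=0$, and
otherwise follows by scaling from \eqref{1.4} and its hyperbolic form.

Conversely, let the expansion be finite. By Proposition \ref{pr4.1} the data are
analytic, so Theorem \ref{th5.2} applies. If $\tM$ is closed, it is a round
sphere of odd dimension. After scaling, Proposition \ref{pr4.2}(ii) applied to
$\tM$ gives $V$.

If $\tM$ is not closed, we are in case (a). A noncompact $2$-connected manifold
of dimension at most $3$ is contractible. By Theorem \ref{th5.2}(iii) there are
no conjugate points, and Proposition \ref{pr4.2}(i) completes the proof.
\end{proof}

The objects in the proof of Theorem \ref{th5.1} can all be written down in the
following case, where the focal set $N$ is not a point.

\begin{Example}\label{ex5.4}
Let $M=S^{m+1}\times\R$, $L=\Delta-m^2/4$ and $x=(x_0,0)$. Write a tangent vector
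as $v=(v',z)$. The first conjugate vectors form the cylinder $|v'|=\pi$ and have
multiplicity $m$. We are in case (P), with
$$N=\{-x_0\}\times\R,\qquad T=\sqrt{\pi^2+z^2},\qquad\beta=\pi/T.$$
With $\rho=|v'|-\pi$ we have $\cE\rho=\pi+\rho$, so $e=T\beta=\pi$. The leading
coefficient $c_0$ is constant, and only $l=0$ occurs. Formula \eqref{5.3} becomes
$$c_k=\frac{(-1)^k}{\pi^k\,k!}\prod_{j=1}^k
\Big(j-\frac m2\Big)\Big(j-1+\frac m2\Big)\,c_0,$$
which is \eqref{1.3} up to the sign of $\rho$.

For odd $m$ the expansion diverges. By Theorem \ref{th5.1} no analytic potential
or connection can repair this. For even $m$ we get $c_k=0$ for $k\geq m/2$, and
\eqref{1.4} shows that the expansion is indeed finite. In particular
$S^3\times S^1$ carries an operator with a finite expansion, although its
curvature is not constant. So the bound $n\leq3$ in Theorem \ref{th5.3}(a) is
sharp.
\end{Example}

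It is natural to expect that every closed manifold on which some real operator
$\Delta+V$ has a finite expansion is locally symmetric with even root
multiplicities. We have not proved this. Among simply connected manifolds, the
first dimension that Theorem \ref{th5.3} leaves open is six, where
$S^3\times S^3$ appears. For expansions that are merely convergent, our method
does not determine the potential on a round sphere, and it gives no obstruction
on manifolds without conjugate points.

\begin{thebibliography}{xxx}

\bibitem{BV} Yu.~Yu.~Berest and A.~P.~Veselov, {\em Huygens' principle and
integrability}, Russian Math. Surveys {\bf 49} (1994), no.~6, 5--77.

\bibitem{BGV} N.~Berline, E.~Getzler and M.~Vergne, {\em Heat kernels and Dirac
operators}, Springer-Verlag, Berlin, 1992.

\bibitem{BH} M.~V.~Berry and C.~J.~Howls, {\em Hyperasymptotics for integrals
with saddles}, Proc. Roy. Soc. London Ser. A {\bf 434} (1991), 657--675.

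\bibitem{Bes} A.~L.~Besse, {\em Manifolds all of whose geodesics are closed},
Springer-Verlag, Berlin, 1978.

\bibitem{BGO} T.~P.~Branson, P.~B.~Gilkey and B.~{\O}rsted, {\em Leading terms in
the heat invariants}, Proc. Amer. Math. Soc. {\bf 109} (1990), 437--450.

\bibitem{BOP} T.~Branson, G.~\'Olafsson and A.~Pasquale, {\em The Paley--Wiener
theorem and the local Huygens' principle for compact symmetric spaces: the even
multiplicity case}, Indag. Math. (N.S.) {\bf 16} (2005), 393--428.

\bibitem{BI} D.~Burago and S.~Ivanov, {\em Riemannian tori without conjugate
points are flat}, Geom. Funct. Anal. {\bf 4} (1994), 259--269.

\bibitem{CFV} O.~A.~Chalykh, M.~V.~Feigin and A.~P.~Veselov, {\em
Multidimensional Baker--Akhiezer functions and Huygens' principle}, Comm. Math.
Phys. {\bf 206} (1999), 533--566.

\bibitem{ChV} O.~A.~Chalykh and A.~P.~Veselov, {\em Integrability and Huygens'
principle on symmetric spaces}, Comm. Math. Phys. {\bf 178} (1996), 311--338.

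\bibitem{DK} D.~M.~DeTurck and J.~L.~Kazdan, {\em Some regularity theorems in
Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 14} (1981), 249--260.

\bibitem{Dun} G.~V.~Dunne, {\em Borel summation and analytic continuation of the
heat kernel on hyperbolic space}, arXiv:2109.03897.

\bibitem{Gil} P.~B.~Gilkey, {\em Invariance theory, the heat equation, and the
Atiyah--Singer index theorem}, 2nd ed., CRC Press, Boca Raton, 1995.

\bibitem{GI} F.~A.~Gr\"unbaum and P.~Iliev, {\em Heat kernel expansions on the
integers}, Math. Phys. Anal. Geom. {\bf 5} (2002), 183--200, arXiv:math/0206089.

\bibitem{Gu} P.~G\"unther, {\em Huygens' principle and hyperbolic equations},
Academic Press, Boston, 1988.

\bibitem{Had} J.~Hadamard, {\em Lectures on Cauchy's problem in linear partial
differential equations}, Yale University Press, New Haven, 1923.

\bibitem{Har} T.~Harg\'e, {\em Borel summation of the small time expansion of the
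heat kernel. The scalar potential case}, arXiv:1301.7742.

\bibitem{Hor} L.~H\"ormander, {\em The analysis of linear partial differential
operators}, Volumes I and III, Springer-Verlag, Berlin, 1983 and 1985.

\bibitem{I1} P.~Iliev, {\em Finite heat kernel expansions on the real line},
arXiv:math-ph/0504046.

\bibitem{I2} P.~Iliev, {\em Heat kernel expansions on the integers and the Toda
lattice hierarchy}, arXiv:math-ph/0605079.

\bibitem{Lag} J.~E.~Lagnese, {\em A solution of Hadamard's problem for a
restricted class of operators}, Proc. Amer. Math. Soc. {\bf 19} (1968), 981--988.

\bibitem{LP} P.~D.~Lax and R.~S.~Phillips, {\em An example of Huygens'
principle}, Comm. Pure Appl. Math. {\bf 31} (1978), 415--421.

\bibitem{Lud} D.~Ludwig, {\em Uniform asymptotic expansions at a caustic}, Comm.
Pure Appl. Math. {\bf 19} (1966), 215--250.

\bibitem{Mil} J.~Milnor, {\em Morse theory}, Princeton University Press,
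Princeton, 1963.

\bibitem{Mor} C.~B.~Morrey, Jr., {\em On the analyticity of the solutions of
analytic non-linear elliptic systems of partial differential equations. I}, Amer.
J. Math. {\bf 80} (1958), 198--218.

\bibitem{War} F.~W.~Warner, {\em The conjugate locus of a Riemannian manifold},
Amer. J. Math. {\bf 87} (1965), 575--604.

\bibitem{Wie} S.~Wiesendorf, {\em Taut submanifolds and foliations}, J.
Differential Geom. {\bf 96} (2014), 457--505.

\bibitem{Yang} C.~T.~Yang, {\em Odd-dimensional wiedersehen manifolds are
spheres}, J. Differential Geom. {\bf 15} (1980), 91--96.

\end{thebibliography}
\end{document}
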